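# Polynomial-size hitting sets for depth-four circuits of bounded top and bottom fan-in, over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all constants $k$ and $\delta$, we give a deterministic polynomial-time black-box identity test for sums of $k$ products of polynomials of degree at most $\delta$, over every field. Polynomial time was previously known for $k\le 3$, for $\delta=1$, and, in characteristic zero, for $\delta=2$. The method also handles factors that are sparse of bounded individual degree, and factors that are sums of univariate polynomials of any degree.

The proof uses no Sylvester–Gallai theorem. It has a parallel in the principle behind the Hilbert zonotope of Babson, Onn and Thomas. We show that if a specialization destroys the algebraic independence of $r$ products, then it kills a coefficient in a relation among just $r+1$ polynomials, each a factor or a variable.

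## 1. Introduction

A $\Sigma^k\Pi\Sigma\Pi^\delta$ circuit over a field $F$ computes a polynomial

$$f=\sum_{i=1}^k\ \prod_j g_{ij}\in F[x_1,\dots,x_n],\qquad \deg g_{ij}\le\delta .$$

A *hitting set* for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. Constructing one is equivalent to deterministic black-box polynomial identity testing.

Hitting sets for unrestricted depth-four circuits would nearly derandomize identity testing in general [AV]. The case of constant $k$ and $\delta$ has been a central open problem since the work of Beecken, Mittmann and Saxena [BMS] and Gupta [Gup].

### 1.1 Previous results

In the table, $d$ is the degree and $S$ is the circuit size. See [KST] for an account as of November 2026.

| Case | Characteristic | Hitting set size | Source |
|---|---|---|---|
| $\delta=1$, any $k$ | any | $\mathrm{poly}(n,d^k)$ | Saxena–Seshadhri [SS] |
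| $k=2$, constant $\delta$ | any | polynomial | [BMS] |
| $k=3$, $\delta=2$ | zero | polynomial | Peleg–Shpilka [PS] |
| $k=3$, constant $\delta$ | zero | polynomial | Garg–Oliveira–Sengupta [GOS] |
| $k=3$, constant $\delta$ | any | polynomial | Guo–Wang [GW], Guo [Guo] |
| constant $k$, $\delta=2$ | zero | polynomial | Garg–Oliveira–Sengupta–Shalmon–Shpilka [GOSSS] |
| any $k,\delta$ | zero or large | $S^{O(\delta^2k\log S)}$ | Dutta–Dwivedi–Saxena [DDS] |

Thus the case $k=4$, $\delta=3$ was open over every field. The results [PS, GOS, GOSSS] rest on constant bounds for the rank of identities, proved through nonlinear Sylvester–Gallai theorems. In positive characteristic, such bounds fail already for $\delta=1$ [KS].

Two other kinds of factors have been studied.

- For sparse factors of bounded individual degree, polynomial time was known for $k=2$ (Bisht–Volkovich [BV]). It was also known for constant $k$ when the whole circuit is multilinear (Saraf–Volkovich [SaV]).
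- For factors that are sums of univariates, [DDS] gave a white-box test in time $S^{O(k7^k)}$ and a hitting set of size $S^{O(k\log\log S)}$, in zero or large characteristic.

### 1.2 New results

We treat a class larger than sums of $k$ products. Let $g_1,\dots,g_m\in F[x_1,\dots,x_n]$ be nonconstant polynomials, called *factors*. A *product* is a rational function $c\prod_j g_j^{e_j}$ with $c\in F^*$ and $e_j\in\mathbb Z$. A polynomial $f$ has *type $k$* over these factors if

$$f=T_0\cdot C(T_1,\dots,T_\ell),\qquad \operatorname{trdeg}_F F(T_1,\dots,T_\ell)\le k-1, \tag{1}$$

where the $T_i$ are products and $C$ is any polynomial over $F$. There is no bound on $m$, on $\ell$, or on the exponents.

Every sum of $k$ products has type $k$, because

$$P_1+\dots+P_k=P_k\,(1+P_1/P_k+\dots+P_{k-1}/P_k).$$

**Theorem 1.** *Let $F$ be any field and let $n,d,k,\delta,s\ge1$. In each case below, the $n$-variate polynomials of degree at most $d$ and type $k$ have an explicit hitting set of at most the stated size.*

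**(a)** *The factors have degree at most $\delta$:*
$$2\,(n+1)^{2\delta^k+k}\,(d+1)^k .$$

**(b)** *The factors have degree at most $\delta$ in each variable, and together involve at most $s$ monomials:*
$$4\,(s+1)^{4(k\delta)^k}\,(n+1)^{k+1}\,(d+1)^k .$$

**(c)** *Each factor is a sum of univariate polynomials:*
$$(nd+1)^{4k}.$$

**(d)** *The factors have degree at most $\delta$, and $\operatorname{char}F=0$:*
$$(nd+1)^{O(\delta k^\delta)} .$$

"Explicit" means that the set depends only on the field and the parameters, and can be listed deterministically in time polynomial in the stated bound. Over $\mathbb Q$ and over finite fields this holds for bit complexity. As usual, if $F$ is too small, the points lie in an extension of polynomial size.

Part (a) settles the $\Sigma^k\Pi\Sigma\Pi^\delta$ problem for all constant $k$ and $\delta$. Part (d) makes the exponent polynomial in $k$ for each fixed $\delta$. Part (a) comes from the following statement, which does not involve the degree of $f$.

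**Theorem 2.** *Let $w\in\mathbb N^n$ be such that the numbers $w\cdot\beta$, for $\beta\in\mathbb N^n$ with $|\beta|\le\delta^k$, are distinct. Let $f\neq0$ have type $k$ over factors of degree at most $\delta$. Then there is a set $I\subseteq[n]$ with $|I|\le k-1$ such that $f$ stays nonzero under the substitution $x_i\mapsto t^{w_i}$ for all $i\notin I$.*

### 1.3 The idea

Babson, Onn and Thomas [BOT] control all initial ideals of all ideals of a given colength at once. There are exponentially many candidate monomial bases. However, every wall between initial ideals comes from a single matroid exchange, and so is orthogonal to a difference of two vectors from one fixed small set. The zonotope generated by these differences, the *Hilbert zonotope*, therefore refines every state polyhedron. Weights can then be chosen without knowing the ideal.

A similar pattern appears in the algebraic matroid of the factors. As in [BMS, ASSS], it suffices to specialize all but $r\le k-1$ variables while keeping $r$ products algebraically independent. Each product may involve all the factors, with arbitrary exponents. Theorem 3 shows that every loss of independence is nevertheless detected by one basis of the matroid together with one further element. Relations among so few polynomials have their coefficients supported on one fixed small set of monomials. It remains to choose a weight that is orthogonal to no difference from that set.

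In fact, the weights of [BOT] themselves work. The vectors with $|\beta|\le\delta^k$ lie in their set $V_N^n=\{\beta:\prod_i(\beta_i+1)\le N\}$ for $N=2^{\delta^k}$. So every positive integer vector in the open normal cone of a vertex of the Hilbert zonotope $\mathcal H_N^n$ satisfies the hypothesis of Theorem 2.

The new ingredient is Theorem 3. Its proof takes initial forms with respect to a valuation, in the spirit of Bieri and Groves [BG].

### 1.4 Classical facts used

**Extension of valuations** [EP, Chapter 3]. A valuation with value group $\mathbb Z$ extends to any finite field extension, separable or not. The new value group contains $\mathbb Z$ with finite index, so it is again infinite cyclic.

**Perron's theorem** [Pł]. Over any field, let $p_1,\dots,p_{N+1}$ be nonconstant polynomials in $N$ variables, of degrees $d_1,\dots,d_{N+1}$. Then $A(p_1,\dots,p_{N+1})=0$ for some nonzero polynomial $A$ of weighted degree at most $d_1\cdots d_{N+1}$, where the $i$-th variable has weight $d_i$.

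**Jacobian criterion** (see [BMS]; used only for part (d)). In characteristic zero, polynomials are algebraically independent if and only if their Jacobian matrix has full row rank.

## 2. A local criterion for preserving independence

Split the variables as $x=(y,z)$, with $y=(y_1,\dots,y_r)$. Let $K$ be a field and let $a\in K^{n-r}$.

A *relation* for $h_0,\dots,h_r\in K[y,z]$ is a nonzero polynomial

$$A=\sum_b c_b(z)\,U^b\in K[z][U_0,\dots,U_r]\qquad\text{with}\qquad A(h_0,\dots,h_r)=0 .$$

The relation *survives at $a$* if $c_b(a)\ne0$ for every $b$ with $c_b\neq0$. The point $a$ is *admissible* for a list of polynomials if every $r+1$ entries of the list have some relation that survives at $a$.

For example, take $r=1$ and the list $y,\ y-z_1,\dots,y-z_{n-1}$. Any two entries differ by $\pm z_i$ or by $z_i-z_j$. So every point with distinct nonzero coordinates is admissible. At such a point, every nonconstant product of the entries stays nonconstant. The next theorem generalizes this.

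**Theorem 3.** *Let $g_1,\dots,g_m\in K[y,z]$ be a list of nonzero polynomials that includes $y_1,\dots,y_r$, and let $a$ be admissible for it. Suppose that*

$$T_i=\prod_{j=1}^m g_j^{e_{ij}}\qquad(1\le i\le r,\quad e_{ij}\in\mathbb Z)$$

*are algebraically independent over $K(z)$. Then $g_j(y,a)\ne0$ for all $j$, and $T_1(y,a),\dots,T_r(y,a)$ are algebraically independent over $K$.*

**Proof.** If there are no $z$-variables, there is nothing to prove. Assume there is at least one.

*Step 1: a valuation.* The elements $T_1,\dots,T_r$ and the $z$-variables form a transcendence basis of $K(y,z)$ over $K$. So $K(T)(z)$ is a rational function field over $K(T)$, and $K(y,z)$ is a finite extension of it.

On $K(T)(z)$, take the order of vanishing at $z=a$. For a polynomial in $K(T)[z]$, this is the least total degree of a term in its expansion in powers of $z-a$. This valuation is trivial on $K(T)$ and has value group $\mathbb Z$. Extend it to a valuation $\nu$ on $K(y,z)$, and rescale so that $\nu$ takes integer values.

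Let $\kappa$ be the residue field of $\nu$, and write $\bar h$ for the residue of an element $h$ with $\nu(h)\geq 0$. By construction:

1. $\nu(T_i)=0$ for all $i$, and $\bar T_1,\dots,\bar T_r$ are algebraically independent over $K$.
2. Every $c\in K[z]$ has $\nu(c)\ge0$ and $\bar c=c(a)$.

Put $\omega_j=\nu(g_j)$. We claim that $\omega_j=0$ for all $j$. Suppose not, and renumber so that $\omega_1\neq0$. Steps 2 and 3 derive a contradiction.

*Step 2: selecting $r+1$ entries.* The elements

$$h_j=g_j^{\omega_1}g_1^{-\omega_j}\qquad(1\le j\le m)$$

have valuation zero, and $h_1=1$. Since $\sum_j e_{ij}\omega_j=\nu(T_i)=0$, we have

$$\prod_j h_j^{e_{ij}}=T_i^{\omega_1}.$$

So the field $K(\bar h_2,\dots,\bar h_m)$ contains $\bar T_1^{\omega_1},\dots,\bar T_r^{\omega_1}$. By property 1, it has transcendence degree at least $r$ over $K$. Hence there is a set $J\subseteq\{2,\dots,m\}$ of size $r$ such that the $\bar h_j$, $j\in J$, are algebraically independent over $K$.

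Put $S=J\cup\{1\}$. For $e\in\mathbb Z^S$, write $g^e=\prod_{j\in S}g_j^{e_j}$ and $e\cdot\omega=\sum_{j\in S}e_j\omega_j$. The lattice

$$\Lambda=\{e\in\mathbb Z^S: e\cdot\omega=0\}$$

has rank $r$, because $|S|=r+1$ and $\omega_1\ne0$. Consider the group homomorphism

$$\chi:\Lambda\to\kappa^*,\qquad \chi(e)=\overline{g^e}.$$

Let $\xi_1,\dots,\xi_r$ be the images of a basis of $\Lambda$. Each $\bar h_j$ with $j\in J$ lies in the image of $\chi$, and hence in $K(\xi_1,\dots,\xi_r)$. Therefore $\xi_1,\dots,\xi_r$ are algebraically independent over $K$. Distinct elements of $\Lambda$ map to distinct Laurent monomials in the $\xi_i$, so

$$\text{the family }(\chi(e))_{e\in\Lambda}\text{ is linearly independent over }K. \tag{2}$$

*Step 3: the initial form of a relation.* By admissibility there is an identity

$$\sum_{b\in B}c_b(z)\,g^b=0,$$

where $B\subset\mathbb N^S$ is finite and nonempty, and $c_b(a)\neq0$ for all $b\in B$. Choose $b_0\in B$ minimizing $b\cdot\omega$, and divide the identity by $g^{b_0}$. Every term now has nonnegative valuation. Taking residues and using property 2 gives

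$$\sum_{b\in B,\ b\cdot\omega=b_0\cdot\omega}c_b(a)\,\chi(b-b_0)=0 .$$

The sum is nonempty, and its coefficients are nonzero elements of $K$. This contradicts (2) and proves the claim.

*Step 4: conclusion.* All the $g_j$, including the variables $y_i$, have valuation zero. So $K[y,z]$ lies in the valuation ring, and

$$g_j(\bar y,a)=\bar g_j\neq0 .$$

In particular, $g_j(y,a)\ne0$. Evaluation at $y=\bar y$ therefore defines a $K$-algebra homomorphism

$$K[y]\Big[1\big/\textstyle\prod_j g_j(y,a)\Big]\longrightarrow\kappa$$

that sends $T_i(y,a)$ to $\bar T_i$. The $\bar T_i$ are algebraically independent over $K$, and hence so are the $T_i(y,a)$. ∎

The proof includes the case $r=0$, in which $J=\emptyset$ and $\Lambda=0$.

To pass from independence to nonvanishing, we use the standard "faithful homomorphism" lemma of [BMS].

**Lemma 4.** *Let $R$ be an $F$-algebra that is a domain, and let $p_1,\dots,p_r\in R$ be a transcendence basis of its fraction field over $F$. Let $\varphi$ be an $F$-algebra homomorphism from $R$ to a field. If the $\varphi(p_i)$ are algebraically independent over $F$, then $\varphi$ is injective.*

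**Proof.** A nonzero $h\in R$ satisfies a polynomial equation over $F[p_1,\dots,p_r]$ with nonzero constant term. If $\varphi(h)=0$, then $\varphi$ kills that constant term. But $\varphi$ is injective on $F[p_1,\dots,p_r]$. ∎

**Proposition 5.** *Let $f\ne0$ have type $k$ over factors $g_1,\dots,g_m\in F[x]$. There is a partition $x=(y,z)$ of the variables, with $r=|y|\le k-1$, that has the following property. For every extension field $K\supseteq F$, and every $a\in K^{n-r}$ that is admissible for the list*

$$\mathcal L=(g_1,\dots,g_m,y_1,\dots,y_r),$$

*we have $f(y,a)\ne0$.*

**Proof.** Write $f$ as in (1), absorbing the scalar coefficients of the $T_i$ into $C$. Renumber so that $T_1,\dots,T_r$ is a transcendence basis of $F(T_1,\dots,T_\ell)$. Extend it to a transcendence basis of $F(x)$ by adding $n-r$ of the variables. Call these variables $z$, and the remaining $r$ variables $y$.

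Algebraic independence of rational functions is preserved when the constant field is extended. So $T_1,\dots,T_r$ are algebraically independent over $K(z)$, and Theorem 3 applies.

Since no $g_j(y,a)$ is zero, substituting $z=a$ defines a homomorphism

$$\varphi:F[x][g_1^{-1},\dots,g_m^{-1}]\to K(y).$$

By Theorem 3 and Lemma 4, $\varphi$ is injective on $F[T_1,\dots,T_\ell]$. Hence $\varphi(C(T_1,\dots,T_\ell))\neq0$. Also $\varphi(T_0)\ne0$, since $T_0$ is a unit. Thus $\varphi(f)\neq0$. ∎

## 3. Small relations

Admissibility involves only $r+1$ polynomials at a time, so it can be certified in bounded degree. The *$y$-coefficients* of $h\in F[y,z]$ are its coefficients as a polynomial in $y$. They lie in $F[z]$.

**Lemma 6.** *Let $h_0,\dots,h_r\in F[y,z]$ be nonconstant, where $|y|=r$.*

1. *If every $h_i$ has total degree at most $\delta$, there is a relation whose coefficients have degree at most $\delta^{r+1}$ in $z$.*
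2. *If every $h_i$ has total degree at most $\Delta$ in $y$, there is a relation whose coefficients are polynomials over $F$, of degree at most $(\Delta+1)^{r+1}$, in the $y$-coefficients of $h_0,\dots,h_r$.*

**Proof.** For part 1, apply Perron's theorem to the $n-r$ variables $z$ together with $h_0,\dots,h_r$. These are $n+1$ nonconstant polynomials in $n$ variables, and the product of their degrees is at most $\delta^{r+1}$.

For part 2, introduce new variables $c=(c_{i\beta})$ and the generic polynomials

$$H_i(c,y)=\sum_{|\beta|\le\Delta}c_{i\beta}\,y^\beta\qquad(0\le i\le r).$$

They are nonconstant and have degree at most $\Delta+1$. Part 1, with $c$ in place of $z$, gives a nonzero $A(c,U)$ such that $A(c,H(c,y))=0$ and $\deg_cA\le D:=(\Delta+1)^{r+1}$.

Let $\gamma$ be the tuple of actual $y$-coefficients, so that $H_i(\gamma,y)=h_i$. The specialization $A(\gamma,U)$ might be zero. We therefore take a lowest-order term of a perturbation, as one does for degenerate resultants [Can]. Expand

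$$A(\gamma+c,U)=\sum_\alpha c^\alpha A_\alpha(U),\qquad A_\alpha\in F[z][U].$$

The coefficients of each $A_\alpha$ are polynomials of degree at most $D$ in $\gamma$. The shift $c\mapsto\gamma+c$ is an automorphism of $F[z][c,U]$, so some $A_\alpha$ is nonzero. Choose such an $\alpha$ with $|\alpha|$ minimal.

Since $H$ is linear and homogeneous in $c$,

$$0=A\big(\gamma+c,\,H(\gamma+c,y)\big)=\sum_{\alpha'}c^{\alpha'}A_{\alpha'}\big(h+H(c,y)\big).$$

By minimality of $|\alpha|$, the coefficient of $c^\alpha$ on the right is $A_\alpha(h_0,\dots,h_r)$. So $A_\alpha$ is the required relation. ∎

**Corollary 7.** *If the substitution $z\mapsto a$ is injective on the $F$-algebra generated by the $y$-coefficients of $h_0,\dots,h_r$, then some relation for $h_0,\dots,h_r$ survives at $a$.*

**Proof.** The coefficients of the relation in Lemma 6(2) lie in that algebra. ∎

## 4. The hitting sets

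Throughout this section, $f\neq 0$ has type $k$. We take the partition $x=(y,z)$, the number $r\le k-1$ and the list $\mathcal L$ from Proposition 5.

### 4.1 Proof of Theorem 2

Let $I$ be the index set of $y$. Take $K=F(t)$ and $a=(t^{w_i})_{i\notin I}$.

By Lemma 6(1), any $r+1$ entries of $\mathcal L$ have a relation whose coefficients lie in $F[z]$ and have degree at most $\delta^{r+1}\le\delta^k$. The substitution $z\mapsto a$ sends distinct monomials of degree at most $\delta^k$ to distinct powers of $t$. So the relation survives at $a$.

Thus $a$ is admissible, and $f(y,a)\ne0$ by Proposition 5. ∎

### 4.2 Three standard tools

From now on, assume $\deg f\le d$.

**From substitutions to points.** Let $\Gamma=(\Gamma_1,\dots,\Gamma_n)$ be a tuple of polynomials in new variables. For $I\subseteq[n]$, let $\Gamma^I$ be the substitution that keeps $x_i$ for $i\in I$ and replaces $x_i$ by $\Gamma_i$ for $i\notin I$.

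A nonzero polynomial cannot vanish on a grid that has, in each variable, more values than its degree in that variable. So if $f\circ\Gamma^I\neq0$, the image of such a grid under $\Gamma^I$ contains a point where $f$ is nonzero. We do not know the right $I$, so we take the union over all $I$ with $|I|\le k-1$. There are at most $(n+1)^{k-1}$ such sets.

We call $\Gamma$ admissible if its $z$-coordinates form an admissible point for $\mathcal L$, over the field of rational functions in the new variables. In that case Proposition 5 gives $f\circ\Gamma^I\ne0$, where $I$ is the index set of $y$.

**Separating weights** (Klivans–Spielman [KlS]). Given $M\ge1$, fix a prime $p$ with $nM^2<p\le2nM^2$. For $\lambda\in\{0,\dots,p-1\}$, put

$$w(\lambda)=(\lambda^i\bmod p)_{i=1}^n .$$

Let $B\subset\mathbb N^n$ consist of at most $M$ vectors, with all entries below $p$. Then some $w(\lambda)$ *separates* $B$, meaning that the numbers $w(\lambda)\cdot\beta$, $\beta\in B$, are distinct. Indeed, for $\beta\ne\beta'$ the polynomial $\sum_i(\beta_i-\beta_i')\lambda^i$ is nonzero modulo $p$. It excludes at most $n$ values of $\lambda$, so fewer than $p$ values are excluded in total.

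Write $t^w=(t^{w_1},\dots,t^{w_n})$. For $\Gamma=t^{w(\lambda)}$, the polynomial $f\circ\Gamma^I$ has degree less than $dp$ in $t$, and at most $d$ in each remaining variable. So a single $\lambda$ contributes at most

$$(n+1)^{k-1}(d+1)^{k-1}\,dp\ \le\ 2M^2(n+1)^k(d+1)^k \tag{3}$$

points.

**The Shpilka–Volkovich map** [ShV]. Choose distinct field elements $\alpha_1,\dots,\alpha_n$. Let $L_1,\dots,L_n$ be the Lagrange polynomials of degree less than $n$ with $L_i(\alpha_j)=1$ if $i=j$ and $0$ otherwise. Define a tuple $G_q$ in $2q$ variables by

$$(G_q)_i=\sum_{l=1}^q v_l\,L_i(u_l)\qquad(1\le i\le n).$$

Its coordinates have degree at most $n$. Let $J=\{j_1,\dots,j_\rho\}\subseteq[n]$ with $\rho\le q$. Set $u_l=\alpha_{j_l}$ for $l\le\rho$, and $v_l=0$ for $l>\rho$. Then coordinate $j_l$ of $G_q$ becomes $v_l$, and all coordinates outside $J$ become $0$. We call this *specializing to $J$*.

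### 4.3 Proof of Theorem 1(a)

Put $D=\delta^k$ and $M=(n+1)^D$. The set $B=\{\beta\in\mathbb N^n:|\beta|\le D\}$ has at most $M$ elements, with entries at most $D<p$. Find a $w(\lambda)$ that separates $B$ by trying every $\lambda$.

By Theorem 2, the points obtained from $\Gamma=t^{w(\lambda)}$ form a hitting set. By (3), its size is at most $2(n+1)^{2\delta^k+k}(d+1)^k$. ∎

### 4.4 Proof of Theorem 1(b)

Put $D=(k\delta)^k$ and $M=(s+1)^D$. Every entry of $\mathcal L$ has total degree at most $r\delta$ in $y$, and $(r\delta+1)^{r+1}\le D$.

The $y$-coefficients of all entries of $\mathcal L$ are supported on a common set of at most $s+1$ monomials in $z$, which we take to include $1$. Let $B$ be the set of exponent vectors of products of $D$ of these monomials, with repetition allowed. We regard $B$ as a subset of $\mathbb N^n$. Then $|B|\le M$, and the entries of its vectors are at most

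$$\delta D\le D^2<4^D\le M^2<p .$$

By Lemma 6(2), any $r+1$ entries of $\mathcal L$ have a relation whose coefficients are supported on $B$. Some $w(\lambda)$ separates $B$, and for that $\lambda$ the tuple $t^{w(\lambda)}$ is admissible.

Since $B$ is unknown, we use all $p\le 2nM^2$ values of $\lambda$. By (3), the total size is at most $4M^4(n+1)^{k+1}(d+1)^k$. ∎

### 4.5 Proof of Theorem 1(c)

We show that $G_k$ is admissible. We may assume that $F$ is algebraically closed, since a hitting set for the class over $\bar F$ is also one for the class over $F$.

Take $r+1$ entries $h_0,\dots,h_r$ of $\mathcal L$. Each is a sum of univariates, so its $y$-coefficients are constants, except possibly $c_j(z)=h_j(0,z)$. The map $c=(c_0,\dots,c_r):F^{n-r}\to F^{r+1}$ has the form

$$c(z)=c(0)+\sum_i\pi_i(z_i),$$

where each $\pi_i:F\to F^{r+1}$ is a polynomial map with $\pi_i(0)=0$.

For a set $J$ of indices of $z$-variables, let $X_J$ be the Zariski closure of

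$$\{c(z): z_i=0\text{ for all }i\notin J\}.$$

Each $X_J$ is irreducible, and $X_J\subseteq X_{J\cup\{i\}}$. Start from $J=\emptyset$, and keep adding an index as long as this strictly enlarges $X_J$. Each addition raises the dimension, so the process stops with $|J|\le r+1\le k$.

For $i\notin J$ and $\xi\in F$, we then have

$$X_J+\pi_i(\xi)\subseteq X_{J\cup\{i\}}=X_J .$$

Applying this to each $i\notin J$ in turn shows that the whole image of $c$ lies in $X_J$.

Now let $P$ be a polynomial with $P(c(z))\ne0$. Then $P$ does not vanish on $X_J$. So $P(c(z))$ stays nonzero when the variables outside $J$ are set to zero. Specializing to $J$ shows that it also stays nonzero under $G_k$. By Corollary 7, $G_k$ is admissible.

Each $f\circ G_k^I$ has at most $3k-1$ variables and degree at most $nd$. The hitting set therefore has size at most

$$(n+1)^{k-1}(nd+1)^{3k-1}\le(nd+1)^{4k}.\qquad ∎$$

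### 4.6 Proof of Theorem 1(d)

Put $q=k^\delta$. As in §4.3, find a weight $w$ that separates all exponent vectors of degree at most $q\delta$. Its entries are below a prime $p\le2n(n+1)^{2q\delta}$. We show that

$$\Gamma=t^w+G_q$$

is admissible.

Take $r+1$ entries of $\mathcal L$. In a polynomial of degree at most $\delta$, the coefficient of $y^\beta$ can be nonconstant only if $|\beta|\le\delta-1$. There are at most $(r+1)^{\delta-1}$ such $\beta$. So the chosen entries have at most $(r+1)^\delta\le q$ nonconstant $y$-coefficients in total. Let $R$ be the $F$-algebra they generate, and choose a transcendence basis $c_1,\dots,c_\rho$ among them. Then $\rho\le q$.

By the Jacobian criterion, there is a set $J$ of $\rho$ indices such that

$$\det\big(\partial c_i/\partial z_j\big)_{1\le i\le\rho,\ j\in J}\neq0 .$$

This determinant has degree at most $q\delta$, so it stays nonzero under the substitution $t^w$.

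Specialize $G_q$ to $J$. The $c_i(\Gamma)$ become polynomials in $v_1,\dots,v_\rho$ over $F(t)$. Their Jacobian determinant at $v=0$ is the determinant above evaluated at $t^w$, which is nonzero. So the specialized polynomials are algebraically independent. Hence $c_1(\Gamma),\dots,c_\rho(\Gamma)$ are algebraically independent over $F$.

By Lemma 4, substituting $\Gamma$ is injective on $R$. By Corollary 7, $\Gamma$ is admissible.

Each $f\circ\Gamma^I$ has degree less than $dp$ in $t$. It has at most $2q+k-1$ other variables, and degree at most $nd$ in each. The hitting set therefore has size at most

$$(n+1)^{k-1}\cdot dp\cdot(nd+1)^{2q+k-1}=(nd+1)^{O(\delta k^\delta)}.\qquad ∎$$

## 5. What remains open

The proof bypasses the rank conjectures of [BMS] and [Gup] and does not establish them. It also does not cover sparse factors of unbounded individual degree, apart from case (c), because the relations of Lemma 6 then have unbounded degree. Finally, we do not know whether the exponent in Theorem 1(a) can be made polynomial in $k$ and $\delta$ simultaneously.

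## References

- **[ASSS]** M. Agrawal, C. Saha, R. Saptharishi, N. Saxena. Jacobian hits circuits. *SIAM J. Comput.* 45 (2016).
- **[AV]** M. Agrawal, V. Vinay. Arithmetic circuits: a chasm at depth four. FOCS 2008.
- **[BG]** R. Bieri, J. R. J. Groves. The geometry of the set of characters induced by valuations. *J. Reine Angew. Math.* 347 (1984).
- **[BMS]** M. Beecken, J. Mittmann, N. Saxena. Algebraic independence and blackbox identity testing. *Inform. and Comput.* 222 (2013). arXiv:1102.2789.
- **[BOT]** E. Babson, S. Onn, R. Thomas. The Hilbert zonotope and a polynomial time algorithm for universal Gröbner bases. *Adv. Appl. Math.* 30 (2003).
- **[BV]** P. Bisht, I. Volkovich. On solving sparse polynomial factorization related problems. FSTTCS 2022; journal version 2025.
- **[Can]** J. Canny. Generalised characteristic polynomials. *J. Symbolic Comput.* 9 (1990).
- **[DDS]** P. Dutta, P. Dwivedi, N. Saxena. Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits. CCC 2021. arXiv:2304.11325.
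- **[EP]** A. J. Engler, A. Prestel. *Valued Fields.* Springer, 2005.
- **[GOS]** A. Garg, R. Oliveira, A. K. Sengupta. Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein–Kelly theorem. arXiv:2504.14729 (2025).
- **[GOSSS]** A. Garg, R. Oliveira, A. K. Sengupta, N. Shalmon, A. Shpilka. Rank bounds and polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits. CCC 2026. ECCC TR26-084.
- **[Guo]** Z. Guo. A note on deterministic PIT for $\Sigma^{[3]}\Pi\Sigma\Pi^{[\delta]}$ circuits. ECCC TR26-168 (2026).
- **[Gup]** A. Gupta. Algebraic geometric techniques for depth-4 PIT and Sylvester–Gallai conjectures for varieties. ECCC, 2014.
- **[GW]** Z. Guo, S. Wang. Deterministic depth-4 PIT and normalization. Preprint, 2025.
- **[KlS]** A. Klivans, D. Spielman. Randomness efficient identity testing of multivariate polynomials. STOC 2001.
- **[KS]** N. Kayal, N. Saxena. Polynomial identity testing for depth 3 circuits. *Comput. Complexity* 16 (2007).
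- **[KST]** N. Kaplan, A. Shpilka, Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106 (2026).
- **[Pł]** A. Płoski. Algebraic dependence of polynomials after O. Perron and some applications. In *Computational Commutative and Non-Commutative Algebraic Geometry*, IOS Press, 2005.
- **[PS]** S. Peleg, A. Shpilka. Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein–Kelly type theorem for quadratic polynomials. STOC 2021.
- **[SaV]** S. Saraf, I. Volkovich. Black-box identity testing of depth-4 multilinear circuits. *Combinatorica* 38 (2018).
- **[ShV]** A. Shpilka, I. Volkovich. Read-once polynomial identity testing. *Comput. Complexity* 24 (2015).
- **[SS]** N. Saxena, C. Seshadhri. Blackbox identity testing for bounded top-fanin depth-3 circuits: the field doesn't matter. *SIAM J. Comput.* 41 (2012).
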